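# Branching Lévy processes and sharp thresholds for invasion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transition from extinction to invasion is sharp for bistable and ignition reaction-diffusion equations in which dispersal follows a symmetric Lévy process. The result holds in every dimension and requires neither moments of the jumps nor symmetry of the initial data. It covers the Laplacian, fractional Laplacians of every order, and convolution operators whose jump rate exceeds the largest slope of the nonlinearity. We show that this bound on the rate cannot be lowered. The proof is a sliding argument, with estimates phrased in terms of a voting dual with marked jumps, similar to that of Becker, Etheridge and Letter [5].

## 1 Introduction

Many phenomena modelled by reaction-diffusion equations need a sufficient push to get started. A small spark is quenched, whereas a large one sets off a flame [14]. An allele that is disadvantaged when rare disappears after a small introduction, but may take over after a large one [3]. The second example is of practical interest in the release of *Wolbachia*-infected mosquitoes, where one wants to know how large a release must be [4].

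Diffusion is often a poor description of how organisms move. Seeds, spores and insects are occasionally carried very far, and it is common to allow for this by replacing the Laplacian with the generator of a jump process. Several tools of the classical theory are then lost. The number of sign changes of a solution can increase, there may be no scaling symmetry, and solutions need not become continuous.

In this work we ask whether such a population still has a single critical release size. The alternative is a whole range of releases which neither die out nor spread. We show that the threshold is sharp unless dispersal is weak enough to let discontinuities persist.

### 1.1 Bistable equations and the size of a release

Consider a diploid population in Hardy–Weinberg proportions, in which the genotypes $aa$, $aA$ and $AA$ have relative fitnesses $1+s(1-2\theta)$, $1-s\theta$ and $1$, with $0<\theta<\frac12$. Heterozygotes are least fit, and $aa$ is fitter than $AA$. In one generation, the frequency $q$ of the $a$-allele changes by $sq(1-q)(q-\theta)+\mathcal O(s^2)$. Rescaling time and adding dispersal with generator $\mathcal L$ leads to
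$$\partial_tu=\mathcal Lu+f(u),\qquad t>0,\ x\in\mathbb R^d, \tag{1.1}$$
with the *bistable* nonlinearity $f(q)=q(1-q)(q-\theta)$. In combustion one instead uses an *ignition* nonlinearity, which vanishes below $\theta$.

For $\mathcal L=\Delta$, $d=1$ and ignition $f$, Kanel' [14] showed in 1964 that the solution started from $\mathbf 1_{[-\lambda,\lambda]}$ tends to $0$ for small $\lambda$ and to $1$ for large $\lambda$. Whether the two regimes meet was settled by Zlatoš [19], who also treated bistable $f$. Du and Matano [10] extended this to general monotone families of compactly supported data by counting sign changes. In higher dimensions, Poláčik [16] proved sharpness for compactly supported data when $0$ is linearly stable, which excludes ignition. Muratov and Zhong [15] used energy methods to treat radially decreasing data.

For convolution operators, the two regimes have been exhibited and estimated [1, 8]. Sharpness has been obtained for a class of one-dimensional bistable problems [18], while the study in [9] indicates that it can fail for weak dispersal. To our knowledge, the general nonlocal problem has remained open, in particular for $d\ge2$ and for ignition nonlinearities.

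Etheridge, Freeman and Penington [11] represented solutions of the Allen–Cahn equation by majority voting on a branching Brownian motion. Becker, Etheridge and Letter [5] carried this over to stable processes in order to study mean curvature flow. Their central device is to *mark* an individual when it makes a large jump, and to control its vote separately. Our splitting of the jumps resembles theirs: we mark a smooth part of the Lévy measure, which yields the compactness that we need and identifies the correct condition on the jump rate. We then use the sliding method of Berestycki and Nirenberg [7], in the form for entire solutions developed in [6].

The paper is organised as follows. Section 2 contains our results. In Section 3 we describe the dual and the estimates that we need. The main comparison is proved in Section 4 and the sharp threshold in Section 5. Two calculations are left to the appendix.

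## 2 Main Results

Let $X$ be a Lévy process in $\mathbb R^d$, $d\ge1$, started at $0$, with generator $\mathcal L$ and Lévy measure $\nu$. Write $P_tw(x)=\mathbb E[w(x+X_t)]$, and let $B_R$ be the open ball of radius $R$ about the origin.

A *datum* is a Borel function $\phi:\mathbb R^d\to[0,1]$. A *solution* of (1.1) on a time interval $I$ is a Borel function $u:I\times\mathbb R^d\to[0,1]$ such that, with $u(t)=u(t,\cdot)$,
$$u(t)=P_su(t-s)+\int_0^sP_rf(u(t-r))\,dr\qquad\text{whenever }[t-s,t]\subset I. \tag{2.1}$$
We write $u^\phi$ for the solution with $u(0)=\phi$. The next two sets of assumptions are in force throughout.

**Assumptions 2.1.** The function $f$ is Lipschitz on $[0,1]$, with constant $L$, and there is $\theta\in(0,1)$ such that the following hold.

- (A) $f(0)=f(1)=0$, and $f>0$ on $(\theta,1)$.
- (B) Either $f=0$ on $[0,\theta]$ (ignition), or $f<0$ on $(0,\theta)$ and $f$ is nonincreasing near $0$ and nondecreasing near $\theta$ (bistable).
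- (C) $f'(q)/f(q)\to\infty$ as $q\downarrow\theta$ through points of differentiability.

Every $C^1$ bistable function with $f'(0)<0<f'(\theta)$ qualifies. Condition (C) also holds if $f$ is convex on a right neighbourhood of $\theta$.

**Assumptions 2.2.** At least one of the following holds.

- (A) $X$ has a nondegenerate Gaussian part.
- (B) $\nu(dh)\ge c|h|^{-d-\alpha}dh$ near the origin, for some $c>0$ and $\alpha\in(0,2)$.
- (C) $\nu(dh)\ge J(h)\,dh$ for some nonnegative $J\in C^1_c$ with $J(0)>0$ and $\int J>\operatorname{ess\,sup}f'$.

Note that (B) implies (C). We call $X$ *regularising* if (A) or (B) holds.

**Definition 2.3.** A solution $u$ *dies out* if $u(t)\to0$ uniformly, and *invades* if $u(t)\to1$ locally uniformly. It *ignites* if, for all $R,\varepsilon>0$, there are arbitrarily large $t$ for which $u(t)\ge1-\varepsilon$ on some ball of radius $R$.

We write $\phi\prec\psi$ if $\phi\le\psi$ and the two data differ on a set of positive measure. When $X$ is not regularising, we require in addition that either $\phi$ is Lipschitz, or $\phi(\cdot+z)\le\psi$ for all sufficiently small $z$.

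Our main theorem is the following.

**Theorem 2.4.** *Let $\phi\prec\psi$, and suppose that $\phi(x)\to0$ as $|x|\to\infty$. Then $u^\phi$ dies out or $u^\psi$ ignites.*

For a process with drift, a solution can ignite and still be swept out of every bounded set. This does not happen if $X$ is *symmetric*, meaning that $X$ and $-X$ have the same law, and $\int_0^1f>0$.

**Theorem 2.5.** *Suppose that $X$ is symmetric and $\int_0^1f>0$. Let $(\phi_\lambda)_{\lambda>0}$ be compactly supported data, continuous in $\lambda$ with respect to the $L^1$ norm, with $\phi_\lambda\prec\phi_\mu$ for $\lambda<\mu$. Write $u_\lambda=u^{\phi_\lambda}$. There is $\lambda_*\in[0,\infty]$ such that*

1. *for $\lambda<\lambda_*$, the solution $u_\lambda$ dies out;*
2. *for $\lambda>\lambda_*$, the solution $u_\lambda$ invades;*
3. *if $0<\lambda_*<\infty$, then $u_{\lambda_*}$ does neither, and every locally uniform limit of $u_{\lambda_*}(t_n,x_n+\cdot)$ with $t_n\to\infty$ is a stationary solution. If moreover $f$ is of ignition type and $X$ is recurrent, then $\|u_{\lambda_*}(t)\|_\infty\to\theta$.*

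*For the family $\phi_\lambda=q\mathbf 1_{B_\lambda}$, with $q\in(\theta,1]$, we have $0<\lambda_*<\infty$.*

**Example 2.6.**

1. For $\mathcal L=-(-\Delta)^{\alpha/2}$, with any $\alpha\in(0,2]$, the process is regularising and no regularity of the data is needed. To our knowledge, the ignition case with nonradial data in $d\ge2$ is new even for $\alpha=2$.
2. Let $\mathcal Lu=\rho(K*u-u)$, where $K$ is an even, lower semicontinuous probability density with $K(0)>0$. Assumption 2.2(C) holds when $\rho>\operatorname{ess\,sup}f'$, whatever the tail of $K$. For the cubic of Section 1.1, this reads $\rho>(1-\theta+\theta^2)/3$.

**Remark 2.7.** The bound on $\rho$ cannot be lowered. Let $K$ be bounded and let $\Lambda>\rho$. Taking $\theta$ small, we can find a smooth bistable $f$ satisfying Assumptions 2.1, with $f'\le\Lambda$, $\int_0^1f>0$ and $f(\frac12)>\rho/2$.

Let $B$ be any ball with $\rho\|K\|_\infty|B|\le-f(\theta/2)$. Then $\frac12\mathbf 1_B$ is a stationary subsolution, and $\mathbf 1_B+\frac\theta2\mathbf 1_{B^c}$ is a stationary supersolution. The solution started from $\mathbf 1_B$ stays between them. Thus, for a whole interval of radii, it neither dies out nor invades.

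We do not decide the borderline case $\rho=\operatorname{ess\,sup}f'$. For the one-dimensional Laplacian, [10, 19] allow somewhat more general $f$ and identify the limit of the critical solution, about which we prove only part (3).

## 3 Voting on a branching Lévy process

### 3.1 A probabilistic dual

Let individuals move as independent copies of $X$, each splitting into three at rate $\beta$. At time $t$, an individual at $y$ votes $1$ with probability $\phi(y)$, and otherwise votes $0$. Votes are passed towards the root. A parent adopts the majority vote of its offspring, except that when exactly one of them votes $1$, it votes $1$ with probability $\pi$. This is the biased rule of [12], placed on a tree of jump processes as in [5].

Suppose that the offspring vote $1$ independently with probability $q$, and let $g(q)$ be the probability that their parent does. The choice $\beta=1-\theta$, $3\pi=(1-2\theta)/(1-\theta)$ gives $\beta(g(q)-q)=q(1-q)(q-\theta)$. Conditioning on the first branching time, the probability $u(t,x)$ that a root at $x$ votes $1$ satisfies
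$$u(t)=e^{-\beta t}P_t\phi+\int_0^t\beta e^{-\beta s}P_sg(u(t-s))\,ds, \tag{3.1}$$
which is equivalent to (2.1).

Other polynomials arise from other voting rules [2]. For a general Lipschitz $f$, take $\beta=L$ and $g(q)=q+f(q)/\beta$. This is a nondecreasing map of $[0,1]$ into itself, so iterating (3.1) produces the solution $u^\phi$.

### 3.2 A coupling of votes

When two data are used on the same tree, a disagreement at the root can be traced to a leaf. The next lemma expresses the difference of two solutions in terms of this single line of descent.

**Lemma 3.1.** *Let $u,v$ be solutions on $[t-s,t]$, and put $D=v-u$. Set $c=(f(v)-f(u))/D$, with $c=0$ where $D=0$. Then*
$$D(t,x)=\mathbb E\Big[D(t-s,x+X_s)\exp\Big(\int_0^sc(t-r,x+X_r)\,dr\Big)\Big]. \tag{3.2}$$
*In particular,*
$$D(t)\ge e^{-Ls}P_sD_+(t-s)-e^{Ls}P_sD_-(t-s),\qquad |D(t)|\le e^{Ls}P_s|D(t-s)|. \tag{3.3}$$

*Proof.* Subtract the identities (3.1) for $u$ and $v$, started at time $t-s$, and use $g(v)-g(u)=(1+c/\beta)D$. On iterating, we find that the line of descent collects a factor $1+c/\beta$ at each point of a Poisson process of rate $\beta$. Given $X$, the expected product of these factors is the exponential in (3.2). Since $|c|\le L$, (3.3) follows. ∎

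Uniqueness and the comparison principle follow from (3.3). We also need a version of Jensen's inequality along the line.

**Lemma 3.2.** *Let $u,v$ be solutions on $[t-s,t]$, let $G$ be convex and $C^1$, and put $N=(G(u)-v)_+$. Then*
$$N(t)\le P_sN(t-s)+\int_0^sP_r\big[\mathbf 1_{\{N>0\}}\big(G'(u)f(u)-f(v)\big)\big](t-r)\,dr.$$

*Proof.* By (2.1) and the Markov property,
$$u(t-r,x+X_r)+\int_0^rf(u(t-r',x+X_{r'}))\,dr'$$
is a bounded martingale, and likewise for $v$. Take càdlàg versions. For a semimartingale $Y$ and a convex function $H$ with left derivative $H'$, the process $H(Y)-\int H'(Y_-)\,dY$ is nondecreasing [17, Chapter IV]. Apply this first to $G$ and then to the positive part, and take expectations. ∎

**Lemma 3.3.**

1. *For all $R>0$ and $T\ge1$ there is $c>0$ such that $\mathbb P[X_t\in dy]\ge c\,dy$ on $B_R$ for every $t\in[1,T]$.*
2. *If $\phi$ vanishes at infinity, then so does $u^\phi(t)$, uniformly on bounded time intervals. If also $u^\phi(t_0)\le\theta$ for some $t_0$, then $u^\phi$ dies out.*

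*Proof.* Write $X=X'+Y$ with independent Lévy processes, where $Y$ is a nondegenerate Brownian motion or the compound Poisson process with jump intensity $J$. The law of $Y_t$ dominates a multiple of Lebesgue measure on any given ball, uniformly for $t\in[1,T]$. In the second case this holds because $J$ is positive near $0$ and any number of jumps may occur. With probability at least $\frac12$, the process $X'$ stays in some fixed ball until time $T$. This proves (1).

The first claim in (2) follows from $u^\phi(t)\le e^{Lt}P_t\phi$. If $u^\phi(t_0)\le\theta$, then this bound persists, so $f(u^\phi)\le0$ afterwards and $u^\phi(t_0+s)\le P_su^\phi(t_0)$. By the central limit theorem for $Y$, we have $\sup_x\mathbb P[x+X_s\in B_R]\to0$ for every $R$. Hence $P_su^\phi(t_0)\to0$ uniformly. ∎

### 3.3 Marked jumps

Under Assumption 2.2(C), we mark the jumps that come from $J$. Just before a marked jump, the probability that an individual votes $1$ is a Lipschitz function of its position, however rough the datum is. The condition $\int J>\operatorname{ess\,sup}f'$ says that the line of descent is marked faster than its weight in (3.2) can grow.

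**Lemma 3.4.** *There are constants $M,\gamma>0$ and $C_t<\infty$ such that, for all data $\phi,\psi$ and all $t\ge1$,*

1. $|u^\phi(t,x+z)-u^\phi(t,x)|\le M|z|+e^{-\gamma t}$;
2. $\|u^\psi(t)-u^\phi(t)\|_\infty\le e^{-\gamma t}+C_t\|\psi-\phi\|_1$.

*Moreover, if $X$ is regularising or $\phi$ is Lipschitz, then $u^\phi(t)$ is Lipschitz, uniformly in $t\ge1$.*

*Proof.* Under Assumption 2.2(A), $X_s$ has a bounded density $p_s$ with $\|\nabla p_s\|_1\le Cs^{-1/2}$. The uniform Lipschitz bound follows from (2.1) with $s=1$, and (2) follows from (3.3).

Under Assumption 2.2(C), put $\gamma=\int J-\operatorname{ess\,sup}f'$ and $\mathcal Jw(x)=\int J(h)w(x+h)\,dh$. The first marked jump occurs at an exponential time of rate $\int J$, independent of the unmarked motion. Split (3.2) at this time and use $c\le\operatorname{ess\,sup}f'$. For the difference $D$ of any two solutions, we obtain
$$\|D(t)\|_\infty\le e^{-\gamma t}\|D(0)\|_\infty+\int_0^te^{-\gamma s}\|\mathcal JD(t-s)\|_\infty\,ds.$$
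By (3.3), $\|\mathcal JD(s)\|_\infty\le\|J\|_\infty e^{Ls}\|D(0)\|_1$, which gives (2).

For $D(t,x)=u(t,x+z)-u(t,x)$ we have $\|\mathcal JD\|_\infty\le\|\nabla J\|_1|z|$. Therefore
$$\|D(t)\|_\infty\le e^{-\gamma t}\|D(0)\|_\infty+\gamma^{-1}\|\nabla J\|_1|z|. \tag{3.4}$$
This proves (1), and also the last claim for Lipschitz $\phi$. Under Assumption 2.2(B), the last claim follows by marking smaller and smaller jumps, as we show in Appendix A.2. ∎

Given solutions $u\le v$, let $\Omega$ be the set of all locally uniform limits $(U,V)$ of
$$\big(u(t_n+\cdot,x_n+\cdot),\ v(t_n+\cdot,x_n+\cdot)\big),\qquad t_n\to\infty,\ x_n\in\mathbb R^d.$$

**Lemma 3.5.** *Every such sequence has a convergent subsequence. The set $\Omega$ is compact and invariant under translations in time and space. Its elements are pairs $U\le V$ of solutions, defined for all $t\in\mathbb R$ and $M$-Lipschitz in $x$. If $\inf_xV(s,x)>\theta$ for some $(U,V)\in\Omega$ and some $s$, then $v$ ignites.*

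*Proof.* By (2.1) and Lemma 3.4(1),
$$\|u(t+s)-u(t)\|_\infty\le s\|f\|_\infty+\mathbb E[1\wedge M|X_s|]+e^{-\gamma t},$$
and similarly for $v$. The translates thus have a common modulus of continuity, up to errors tending to zero, and the Arzelà–Ascoli argument applies. Limits satisfy (2.1) by dominated convergence. They share this modulus, and a diagonal argument shows that they form a closed set. Translation invariance is immediate.

If $\inf_xV(s,x)>\theta$, comparison with a spatially constant solution gives $V(t)\to1$ uniformly. The constant $1$ is then the second component of an element of $\Omega$, so $v$ ignites. ∎

## 4 Comparing two releases

We shall show that the larger solution eventually dominates every translate of the smaller one. The difficulty is that the two might approach each other, or both flatten out at height $\theta$, where translation gains nothing.

To exclude this, we keep track of a horizontal advantage and a vertical advantage at the same time. Each one prevents the loss of the other. The first has a precedent in the use of spatial derivatives to prove instability in [16], and the second in the comparison of solutions by their ratio in [19].

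### 4.1 Two comparison lemmas

In Appendix A.1 we find $a\in(0,\theta/3)$, $p\ge2$ and $\delta\in(0,(1-\theta)/2)$ with the following properties. The function $f$ is nonincreasing on $[0,3a]$, and $\Phi(q)=(q-a)_+^p$ satisfies
$$f(q+b\Phi(q))\ge(1+b\Phi'(q))f(q)\qquad\text{for }0\le q\le\theta+\delta,\ 0\le b\le\delta. \tag{4.1}$$

The next two lemmas extend an advantage from the region where the smaller solution is large to the whole space. We write $u_z(t,x)=u(t,x+z)$.

**Lemma 4.1.** *Let $u,v$ be solutions and let $0<b\le\delta$. Suppose that $v\ge u+b\Phi(u)$ at time $0$, and that for $t<T$ we have $v\ge u+b$ wherever $u\ge\theta+\delta$. Then $v\ge u+b\Phi(u)$ everywhere for $t<T$.*

*Proof.* Apply Lemma 3.2 with $G(q)=q+b\Phi(q)$. Since $\Phi\le1$, we have $u<\theta+\delta$ on $\{N>0\}$. On that set, (4.1) gives
$$G'(u)f(u)-f(v)\le f(G(u))-f(v)\le LN.$$
Hence $N(t)\le L\int_0^tP_rN(t-r)\,dr$, and iteration gives $N=0$. ∎

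**Lemma 4.2.** *For each $M'>0$ there is a function $\omega$, with $\omega(t)\to0$ as $t\to\infty$, with the following property. Let $u\le v$ be solutions, with $u$ being $M'$-Lipschitz in $x$ for all $t\ge0$, and let $z\in\mathbb R^d$. Suppose that for $t<T$ we have $v\ge u_z$ wherever $u_z\ge3a$. Then*
$$u_z(t)\le v(t)+\omega(t)|z|\qquad\text{for }t<T.$$

*Proof.* We may assume that $z\ne0$. Put $N=(u_z-v)_+$. On $\{N>0\}$ we have $v<u_z<3a$, and so $f(u_z)\le f(v)$. Lemma 3.2 gives $N(t+s)\le P_sN(t)$ for $t+s<T$. Thus $n(t)=\|N(t)\|_\infty/|z|$ is nonincreasing.

Let $w=(u_z-u)/|z|$. Then $|w|\le M'$ and $N/|z|\le w_+$, so $n(0)\le M'$. Since $0\le u\le1$, the integral of $w(t)$ over any ball of radius $R$ is at most
$$|B_R\,\triangle\,(B_R+z)|/|z|\le CR^{d-1}.$$

Fix $m>0$, and choose $R=R(m)$ so that the average of $w(t)$ over each such ball is at most $m/4$. Since $w\ge-M'$, we have $w(t)\le m/2$ on a fraction at least $m/(2m+4M')$ of each ball.

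If $n(t)\ge m$ and $t+1<T$, Lemma 3.3(1) now gives $n(t+1)\le n(t)-c$, where $c=c(m,M')>0$. So $n(t)\le m$ once $t\ge M'/c+2$. As $m$ was arbitrary, the lemma follows. ∎

### 4.2 Generation of the gap

**Proposition 4.3.** *Let $\phi,\psi$ be as in Theorem 2.4, and suppose that $u^\psi$ does not ignite. Then there is $b>0$ such that*
$$u^\psi\ge u^\phi+b\,\Phi(u^\phi)\qquad\text{for all }t\ge1.$$

*Proof.* Put $u(t)=u^\phi(t+1)$ and $v(t)=u^\psi(t+1)$. By Definition 2.3 and Lemma 3.4, at least one of the following holds:

- (i) $u$ is Lipschitz in $x$, uniformly in $t\ge0$;
- (ii) $v\ge u_z$ everywhere, for all sufficiently small $z$.

For $\epsilon\in(0,1]$ and $\ell\in(0,\delta]$, consider the following statements about a time $t$:

- (H) $v(t,x)\ge u(t,x+z)$ whenever $|z|\le\ell$ and $u(t,x+z)\ge3a$;
- (V) $v(t,x)\ge u(t,x)+\epsilon\ell$ whenever $u(t,x)\ge\theta+\delta$.

Let $T_{\epsilon,\ell}$ be the infimum of the times at which one of them fails.

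*Step 1: both statements hold for a long time.* Fix $T<\infty$. By Lemma 3.3(2), there is $R$ such that $u<a$ outside $B_R$ during $[0,T]$. By (3.3) and Lemma 3.3(1), $v-u$ has a positive lower bound on $[0,T]\times B_{R+1}$.

Therefore, for small $\ell$, (V) holds on $[0,T]$, and $v\ge u+\epsilon\ell\Phi(u)$ at time $0$. In case (i) the Lipschitz bound shows that (H) also holds on $[0,T]$ for small $\ell$. In case (ii), (H) holds at all times. Thus $T_{\epsilon,\ell}\to\infty$ as $\ell\to0$.

From now on $\ell$ is small. Lemmas 4.1 and 4.2 give, for $t<T_{\epsilon,\ell}$,
$$v(t)\ge u(t)+\epsilon\ell\,\Phi(u(t)), \tag{4.2}$$
$$u_z(t)\le v(t)+\omega(t)\ell\qquad\text{for }|z|\le\ell, \tag{4.3}$$
where we take $\omega=0$ in case (ii).

If some $T_{\epsilon,\ell}$ is infinite, then (4.2) proves the proposition. Suppose that all are finite, and fix $\epsilon$. Choose $\ell_n\to0$ and points $(t_n,x_n)$ at which (H) or (V) fails, with $t_n<T_{\epsilon,\ell_n}+1$. Then $t_n\to\infty$, and (4.2) and (4.3) hold at time $t_n-1$. After passing to a subsequence, the same statement fails for every $n$, and the translates about $(t_n,x_n)$ converge to some $(U,V)\in\Omega$. Put $W=U(-1)$.

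*Step 2: the statement that fails is not (H).* Suppose that $|z_n|\le\ell_n$ and $u(t_n,x_n+z_n)\ge3a$, and that $D_n=v-u_{z_n}$ is negative at $(t_n,x_n)$. We may assume that $z_n/\ell_n\to\xi$. By (3.3) and (4.3),
$$P_1\big[(D_n)_+(t_n-1)\big](x_n)\le e^{2L}\omega(t_n-1)\ell_n.$$
By Lemma 3.3(1), $\ell_n^{-1}(D_n)_+(t_n-1,x_n+\cdot)$ therefore tends to $0$ in $L^1_{\rm loc}$.

At time $t_n-1$, (4.2) gives
$$\frac{u_{z_n}-u}{\ell_n}\ge\epsilon\,\Phi(u)-\frac{(D_n)_+}{\ell_n}.$$
In the limit, $\xi\cdot\nabla W\ge\epsilon\Phi(W)$ in the sense of distributions. Since $W$ is continuous and $\Phi$ is nonnegative and nondecreasing, it follows that
$$W(y+s\xi)\ge W(y)+\epsilon s\,\Phi(W(y))\qquad\text{for all }y\in\mathbb R^d,\ s\ge0.$$
As $W\le1$, this forces $W\le a$. By comparison, $U(0)\le a$, which contradicts $U(0,0)\ge3a$.

*Step 3: failure of (V) implies ignition.* We now know that $u(t_n,x_n)\ge\theta+\delta$ and $(v-u)(t_n,x_n)<\epsilon\ell_n$. By (3.3) and Lemma 3.3(1), for every $R$,
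$$\int_{B_R}(v-u)(t_n-1,x_n+y)\,dy\le C_R\,\epsilon\ell_n,$$
where $C_R$ does not depend on $n$ or $\epsilon$.

For any unit vector $e$, (4.3) gives $u_{\ell_ne}-u\le v-u+\omega(t_n-1)\ell_n$ at time $t_n-1$. Divide by $\ell_n$ and pass to the limit. We obtain
$$U(0,0)\ge\theta+\delta,\qquad\int\chi\;e\cdot\nabla W\le C_R\,\epsilon, \tag{4.4}$$
for all $R$, all unit vectors $e$, and all $\chi\in C_c^\infty(B_R)$ with $0\le\chi\le1$.

Such a pair $(U,V)$ exists for every $\epsilon$. By compactness of $\Omega$, some pair satisfies (4.4) with $\epsilon=0$. For this pair $U(-1)$ is constant in space, and hence so is $U(0)$. Thus $V(0)\ge U(0)\ge\theta+\delta$ everywhere, and $v$ ignites by Lemma 3.5. This contradicts our hypothesis. ∎

### 4.3 Propagation of the gap

*Proof of Theorem 2.4.* Suppose that $u=u^\phi$ does not die out and $v=u^\psi$ does not ignite. By Proposition 4.3,
$$V\ge U+b\,\Phi(U)\qquad\text{for all }(U,V)\in\Omega. \tag{4.5}$$
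Define
$$Z=\{z\in\mathbb R^d:\ V\ge U_z\text{ for all }(U,V)\in\Omega\}.$$
This set is closed and contains $0$. We show that it is open. Fix $z\in Z$, and put
$$\kappa=\inf\{V(0,0)-U(0,z):\ (U,V)\in\Omega,\ U(0,z)\ge2a\}.$$

Suppose that $\kappa=0$. By compactness the infimum is attained. For the minimising pair, $V-U_z$ is nonnegative and vanishes at $(0,0)$. By (3.3), Lemma 3.3(1) and continuity, $V(-1)=U_z(-1)$. With $W=U(-1)$, (4.5) becomes
$$W(y+z)\ge W(y)+b\,\Phi(W(y))\qquad\text{for all }y.$$
Iterating gives $W(y+kz)\ge W(y)+kb\,\Phi(W(y))$ for every $k\in\mathbb N$, so $W\le a$. Then $U(0)\le a$, which contradicts $U(0,z)\ge2a$. Hence $\kappa>0$.

Now let $M|z'-z|\le\min(\kappa,a)$, and take any $(U,V)\in\Omega$. Wherever $U_{z'}\ge3a$, we have $U_z\ge2a$. By translation invariance of $\Omega$, at such points $V\ge U_z+\kappa\ge U_{z'}$. Lemma 4.2, applied from time $t-s$, gives $U_{z'}(t)\le V(t)+\omega(s)|z'|$. Letting $s\to\infty$ shows that $z'\in Z$.

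It follows that $Z=\mathbb R^d$. In other words,
$$\inf_xV(t,x)\ge\sup_xU(t,x)\qquad\text{for all }t\text{ and all }(U,V)\in\Omega.$$
Since $v$ does not ignite, Lemma 3.5 implies that $U\le\theta$ for every pair.

On the other hand, $\sup_xu(t,x)>\theta$ for every $t$, by Lemma 3.3(2). So some pair has $U(0,0)=\theta$. Apply (3.3) and Lemma 3.3(1) to $U$ and the constant solution $\theta$, to get $U(-1)\equiv\theta$. By (4.5),
$$V(-1)\ge\theta+b\,\Phi(\theta)>\theta.$$
Thus $v$ ignites, a contradiction. ∎

## 5 Invasion

In this section $X$ is symmetric and $\int_0^1f>0$. The operator $-\mathcal L$ is then self-adjoint and nonnegative on $L^2$. Its Fourier symbol $\Upsilon$ is continuous, vanishes at $0$, and grows at most quadratically. Put $F(q)=\int_0^qf$ and
$$\mathcal E(w)=\tfrac12\|(-\mathcal L)^{1/2}w\|_2^2-\int F(w).$$

We use the standard energy identity [13, Theorem 3.6]. If $\phi\in L^2$, then
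$$\mathcal E(u^\phi(s))-\mathcal E(u^\phi(t))=\int_s^t\|\partial_ru^\phi\|_2^2\,dr\qquad\text{for }0<s<t. \tag{5.1}$$
This also holds for $s=0$ if $\phi\in C_c^\infty$, and $\mathcal E(u^\phi(1))$ is bounded in terms of $\|\phi\|_2$. Since $F\le0$ on $[0,\theta]$, a solution that dies out has nonnegative energy at all large times, and hence at all times.

Let $Q_q$ solve $Q'=f(Q)$ with $Q(0)=q$. By comparison and (3.3), if $u(t)\ge q$ on $B_R$, then
$$u(t+s,x)\ge Q_q(s)-e^{Ls}\,\mathbb P[|x+X_s|\ge R]. \tag{5.2}$$

**Proposition 5.1.** *There are $q_0\in(\theta,1)$ and $r>0$ such that the solution started from $\zeta=q_0\mathbf 1_{B_r}$ invades. Consequently, every solution that ignites also invades.*

*Proof.* Since $F(1)>0$, there is $\chi\in C_c^\infty$ with $0\le\chi<1$ and $\int F(\chi)>0$. With the unitary Fourier transform,
$$R^{-d}\mathcal E(\chi(\cdot/R))=\tfrac12\int\Upsilon(\xi/R)|\hat\chi(\xi)|^2\,d\xi-\int F(\chi).$$
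By dominated convergence this is negative for large $R$. For such an $R$, the solution started from $\chi(\cdot/R)$ does not die out.

Choose $q_0\in(\max\chi,1)$ and a ball $B_r$ containing the support of $\chi(\cdot/R)$. Necessarily $q_0>\theta$. By Theorem 2.4, $w=u^\zeta$ ignites. There are therefore $T>0$ and $y\in\mathbb R^d$ such that
$$w(T)\ge\zeta(\cdot-y-z)\qquad\text{for all }|z|\le1.$$
Since $w$ is even in $x$, the same holds with $-y$ in place of $y$. Applying the two inequalities in succession gives $w(2T)\ge\zeta(\cdot-z)$ for $|z|\le2$. By induction, $w(2nT)\ge q_0$ on $B_{2n}$.

Now use (5.2) with $t=2nT$ and $s\in[S,S+2T]$. For every $S$, it gives $\liminf_{t\to\infty}w(t,x)\ge Q_{q_0}(S)$, locally uniformly in $x$. Since $Q_{q_0}(S)\to1$, the solution $w$ invades.

Finally, a solution that ignites lies above a translate of $\zeta$ at some time, and so invades by comparison. ∎

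*Proof of Theorem 2.5.* Let $\lambda_*$ be the supremum of those $\lambda$ for which $u_\lambda$ dies out, with $\lambda_*=0$ if there are none. Comparison gives (1). If $\lambda>\lambda_*$, choose $\mu\in(\lambda_*,\lambda)$. Since $u_\mu$ does not die out, Theorem 2.4 and Proposition 5.1 give (2).

Next we show that both outcomes are open conditions on $\lambda$. If $u_\lambda$ dies out, choose $t\ge1$ with $\|u_\lambda(t)\|_\infty+e^{-\gamma t}<\theta$. By Lemma 3.4(2), $u_\mu(t)\le\theta$ for $\mu$ near $\lambda$, so $u_\mu$ dies out by Lemma 3.3(2). If $u_\lambda$ invades, choose $t\ge1$ with $\inf_{B_r}u_\lambda(t)-e^{-\gamma t}>q_0$. Then $u_\mu(t)\ge\zeta$ for $\mu$ near $\lambda$, so $u_\mu$ invades. Hence, if $0<\lambda_*<\infty$, the solution $u_{\lambda_*}$ does neither.

For $\lambda<\lambda_*$, (5.1) gives
$$\int_1^\infty\|\partial_tu_\lambda\|_2^2\,dt\le\mathcal E(u_\lambda(1))\le C,$$
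with $C$ independent of $\lambda$. By (3.3), $u_\lambda\to u_{\lambda_*}$ in $L^2$ as $\lambda\uparrow\lambda_*$, uniformly on bounded time intervals. The same bound therefore holds at $\lambda_*$. It follows that every limit of $u_{\lambda_*}$ in the sense of Lemma 3.5 is a stationary solution $W$.

Suppose that $f$ is of ignition type and $X$ is recurrent. Since $f\ge0$, the process $W(X_s)$ is a bounded supermartingale, and so converges. By recurrence and Lemma 3.3(1), $X$ visits every ball at arbitrarily large times. Thus the continuous function $W$ is constant. Its value is a zero of $f$, and is not $1$ by Proposition 5.1, so $W\le\theta$. Since $\|u_{\lambda_*}(t)\|_\infty>\theta$ for all $t$ by Lemma 3.3(2), this proves (3).

It remains to consider $\phi_\lambda=q\mathbf 1_{B_\lambda}$. Here $\phi_\lambda(\cdot+z)\le\phi_\mu$ for $|z|\le\mu-\lambda$, so the family satisfies our hypotheses. Comparing $u_\lambda$ with the zero solution in Lemma 3.4(2) shows that $\lambda_*>0$. Choose $s$ with $Q_q(s)>q_0$. By (5.2), $u_\lambda(s)\ge\zeta$ for large $\lambda$, and so $\lambda_*<\infty$. ∎

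## A Appendix

### A.1 Construction of $\Phi$

Choose $a\in(0,\theta/3)$ so that $f$ is nonincreasing on $[0,3a]$. In the ignition case, set $\theta_1=a$ and $p=2$. In the bistable case, choose $\theta_1\in(a,\theta)$ so that $f$ is nondecreasing on $[\theta_1,\theta]$, and then $p\ge2$ so that $p\min_{[a,\theta_1]}|f|\ge L$.

By Assumption 2.1(C), there is $\delta\in(0,(1-\theta)/2)$ such that
$$f'\ge\frac{p\,f}{\theta-a}\qquad\text{almost everywhere on }(\theta,\theta+2\delta). \tag{A.1}$$
In particular, $f$ is nondecreasing on $[\theta_1,\theta+2\delta]$.

For $q\le a$, (4.1) is an equality. For $q>a$, put $h=b\Phi(q)\le\delta$. We must show that
$$f(q+h)-f(q)\ge\frac{p\,h\,f(q)}{q-a}.$$

- If $a<q\le\theta_1$, the right side is at most $-Lh$.
- If $\theta_1<q\le\theta$, the right side is nonpositive and the left side is nonnegative.
- If $\theta<q\le\theta+\delta$, then by (A.1) the left side is at least $phf(q)/(\theta-a)$.

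This proves (4.1).

### A.2 Regularisation by stable-like jumps

Suppose that Assumption 2.2(B) holds. Fix a solution $u$ and $z\ne0$, and put $n(t)=\|u_z(t)-u(t)\|_\infty/|z|$. Take $\chi\in C_c^1(B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$.

For small $\varrho$, we may mark the jumps that come from $J(h)=c\varrho^{-d-\alpha}\chi(h/\varrho)$. Then (3.4) gives
$$n(t+s)\le\exp(-c_1\varrho^{-\alpha}s)\,n(t)+C_1/\varrho, \tag{A.2}$$
where $c_1,C_1>0$ do not depend on $\varrho$, $z$ or $u$.

Suppose that $n(t)\le2^k$ with $k\ge k_0$, where $k_0$ is large. Taking $\varrho=C_12^{2-k}$ and $s_k=c_1^{-1}\varrho^\alpha\log4$, we obtain $n(t+s_k)\le2^{k-1}$. We may enlarge $k_0$ so that $\sum_{k\ge k_0}s_k\le1$.

Since $n(0)\le1/|z|<\infty$, there is a time $t_0\le1$ with $n(t_0)\le2^{k_0}$. By (A.2) with a fixed $\varrho$, the function $n$ is bounded on $[1,\infty)$ by a constant independent of $z$. This completes the proof of Lemma 3.4.

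## References

[1] M. Alfaro, A. Ducrot and H. Kang. Quantifying the threshold phenomenon for propagation in nonlocal diffusion equations. *SIAM J. Math. Anal.* 55 (2023).

[2] J. An, C. Henderson and L. Ryzhik. Voting models and semilinear parabolic equations. *Nonlinearity* 36 (2023).

[3] D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. *Adv. Math.* 30 (1978).

[4] N. H. Barton and M. Turelli. Spatial waves of advance with bistable dynamics: cytoplasmic and genetic analogues of Allee effects. *Am. Nat.* 178 (2011).

[5] K. Becker, A. Etheridge and I. Letter. Branching stable processes and motion by mean curvature flow. arXiv preprint (2023).

[6] H. Berestycki and F. Hamel. Generalized transition waves and their properties. *Comm. Pure Appl. Math.* 65 (2012).

[7] H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. *Bol. Soc. Brasil. Mat.* 22 (1991).

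[8] H. Berestycki and N. Rodríguez. A non-local bistable reaction-diffusion equation with a gap. *Discrete Contin. Dyn. Syst.* 37 (2017).

[9] C. Besse, A. Capel, G. Faye and G. Fouilhé. Asymptotic behavior of nonlocal bistable reaction-diffusion equations. *Discrete Contin. Dyn. Syst. Ser. B* 28 (2023).

[10] Y. Du and H. Matano. Convergence and sharp thresholds for propagation in nonlinear diffusion problems. *J. Eur. Math. Soc.* 12 (2010).

[11] A. Etheridge, N. Freeman and S. Penington. Branching Brownian motion, mean curvature flow and the motion of hybrid zones. *Electron. J. Probab.* 22 (2017).

[12] A. Etheridge, M. Gooding and I. Letter. On the effects of a wide opening in the domain of the (stochastic) Allen–Cahn equation and the motion of hybrid zones. *Electron. J. Probab.* 27 (2022).

[13] H. Brezis. *Opérateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert.* North-Holland, 1973.

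[14] Ya. I. Kanel'. Stabilization of the solutions of the equations of combustion theory with finite initial functions. *Mat. Sb.* 65 (1964).

[15] C. B. Muratov and X. Zhong. Threshold phenomena for symmetric-decreasing radial solutions of reaction-diffusion equations. *Discrete Contin. Dyn. Syst.* 37 (2017).

[16] P. Poláčik. Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\mathbb R^N$. *Arch. Ration. Mech. Anal.* 199 (2011).

[17] P. Protter. *Stochastic Integration and Differential Equations*, second edition. Springer, 2004.

[18] H. Zhang, Y. Li and X. Yang. Threshold solutions for nonlocal reaction diffusion equations. *Commun. Math. Res.* 38 (2022).

[19] A. Zlatoš. Sharp transition between extinction and propagation of reaction. *J. Amer. Math. Soc.* 19 (2006).
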